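\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\g}{\mathbf g}
\newcommand{\D}{\mathbf D}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\U}{\mathbf U}
\newcommand{\bI}{\mathbf I}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\dq}{\delta q}
\newcommand{\kl}{{k_*}}
\newcommand{\vh}{\hat v}
\newcommand{\Kh}{\widehat K}
\newcommand{\Kc}{\check K}
\newcommand{\ch}{\mathfrak e}
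\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\WW}{\mathcal W}
\newcommand{\Ll}{\mathbb L}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Kk}{\mathbb K}
\newcommand{\Tt}{\mathbb T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sn}{\mathsf n}

\title{Stability of Big Bang and Big Crunch Singularities\\
for the Einstein--Maxwell--Scalar Field--Boltzmann System\\
in the Strong Sub-Critical Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the nonlinear stability of Kasner singularities, without symmetry, when the matter contains a gas of colliding particles. The gas obeys the Boltzmann equation and, if massive, may be charged. Toward a Big Crunch the result holds in every space dimension $D\ge3$, for all strongly sub-critical exponents and for every bounded cross section. This includes hard spheres, for which collisions need not die out. Toward a Big Bang the Boltzmann equation runs backward, and we prove stability and positivity for massive particles with soft cross sections. This extends the theorem of An--He--Shen \cite{AHS} from Vlasov matter to Boltzmann matter. For $D\ge10$ it also gives stable singularity formation for the Einstein--Boltzmann equations with no other matter.
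\end{abstract}

\tableofcontents

\section{Introduction}
Density and particle energy diverge at a cosmological singularity, so this is where collisions between particles should be most frequent. The basic models of such singularities are the Kasner spacetimes. It is natural to ask whether they remain stable when the particles collide.

Stable Big Bang formation without symmetry was first proved by Rodnianski--Speck \cite{RS1,RS2}. Fournodavlos--Rodnianski--Speck \cite{FRS} treated all sub-critical Kasner solutions of the Einstein--scalar field system, and Oude Groeniger--Petersen--Ringstr\"om \cite{GPR} removed the need for a background solution. Localized results are due to Beyer--Oliynyk \cite{BO}, Beyer--Oliynyk--Zheng \cite{BOZ}, Zheng \cite{Zheng} and Franco-Grisales \cite{FG}. For collisionless matter, Fajman--Urban \cite{FU} proved the past stability of FLRW solutions, and Urban \cite{Urban} treated $2+1$ dimensions. The work closest to ours is that of An--He--Shen \cite{AHS}. They introduced the strong sub-critical condition, and under it they proved stability in $3+1$ dimensions with a Maxwell field and massless, uncharged Vlasov matter.

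Much less is known with collisions. Local existence for the Einstein--Maxwell--Boltzmann system goes back to Bancel--Choquet-Bruhat \cite{BCB}; see also Lee--Rendall \cite{LR}. Lee--Nungesser--Tod \cite{LNT} and Lee--Nungesser--Stalker--Tod \cite{LNST} constructed spatially homogeneous solutions with an initial singularity. Strain--Taylor--Velozo Ruiz \cite{STV} studied the massless Boltzmann equation on fixed FLRW backgrounds, toward the future. We know of no earlier result on stable singularity formation for the Einstein--Boltzmann equations without symmetry. This paper proves one.

\subsection{The Einstein--Maxwell--Scalar Field--Boltzmann System}
On a spacetime of dimension $D+1\ge4$ with metric $\g$ and connection $\D$, we consider
\begin{gather}
\Ric_{\mu\nu}-\tfrac12\mathbf R\g_{\mu\nu}
=\D_\mu\psi\D_\nu\psi-\tfrac12\g_{\mu\nu}\D^\alpha\psi\D_\alpha\psi
+F_{\mu\alpha}{F_\nu}^\alpha-\tfrac14\g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta}+T_{\mu\nu},\label{Einstein}\\
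\Box_\g\psi=0,\qquad dF=0,\qquad \D^\nu F_{\mu\nu}=J_\mu,\label{fields}\\
Xf=v^0\big(Q^+(f,f)-Q^-(f,f)\big).\label{Boltzmann}
\end{gather}
The gas has finitely many species, with a common mass $m\ge0$ and charges $\ch_a$. If $m=0$, all charges are zero. In an orthonormal frame a momentum is $(v^0,v)$, with $v\in\mathbb R^D$ and $v^0=\sqrt{m^2+|v|^2}$; we exclude $v=0$ when $m=0$. We write $\vh=v/v^0$. \emph{The species label is treated as part of $v$, and $dv$ includes the sum over species.} The vector field $X$ generates the motion $\D_vv^\mu=\ch{F^\mu}_\nu v^\nu$, and
\[
T_{\mu\nu}=\int v_\mu v_\nu f\,\frac{dv}{v^0},\qquad J_\mu=\int\ch\,v_\mu f\,\frac{dv}{v^0}.
\]

For two momenta $v,u$, let $P$ be their sum and let $s=-\g(P,P)$. The outgoing momenta of an elastic collision are
\[
v'=\tfrac12P+\tfrac12\sqrt{s-4m^2}\,\omega,\qquad u'=\tfrac12P-\tfrac12\sqrt{s-4m^2}\,\omega .
\]
Here $\omega$ lies in the unit sphere of $P^\perp$, which carries its normalized measure $d\omega$. The particles $v',u'$ have the species of $v,u$ respectively. The gain and loss terms are
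\begin{gather*}
Q^+(f,h)(v)=\iint\frac{\BB}{v^0u^0}f(v')h(u')\,d\omega\,du,\\
Q^-(f,h)=f\,\nu[h],\qquad \nu[h](v)=\iint\frac{\BB}{v^0u^0}h(u)\,d\omega\,du .
\end{gather*}
The kernel $\BB=\BB_{ab}=\BB_{ba}$ is a measurable function of $s$ and of the angle between $\omega$ and $v-u$. We always assume
\begin{equation}\label{kernel}
0\le\BB\le C_\BB\,s .
\end{equation}
Up to a constant, $\BB$ is $\sqrt{s(s-4m^2)}$ times the differential cross section; see \cite{Strain}. Hence \eqref{kernel} holds for every bounded cross section, in particular for hard spheres. The case $\BB=0$ is the Vlasov equation.

An initial data set consists of a metric $\mathring g$, a second fundamental form $\mathring k$, the values $\mathring\psi,\mathring\phi$ of $\psi$ and of its normal derivative, and $\mathring F,\mathring f$. It must satisfy the Einstein and Maxwell constraints.

\subsection{Kasner Solutions and Strong Sub-Critical Condition}
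Let $t$ be the proper time from the singularity and put $\tau=-\log t$. The Kasner solutions on $\mathbb R\times\Tt^D$ are
\begin{equation}\label{Kasner}
\g=-e^{-2\tau}d\tau^2+\sum_Ie^{-2q_I\tau}(dx^I)^2,\qquad\psi=\Phi_0\tau,\qquad F=0,\qquad f=0,
\end{equation}
where $\sum q_I=1$ and $\sum q_I^2=1-\Phi_0^2$. Set $q_M=\max q_I>0$, $q_m=\min q_I$ and $\dq=q_M-q_m$.

\begin{df}[\cite{AHS}]
The solution \eqref{Kasner} is \textbf{strongly sub-critical} if
\begin{equation}\label{strong}
\max_{I,J,L}\{q_I+q_J-q_L\}=q_M+\dq<1 .
\end{equation}
\end{df}
When $D=3$, condition \eqref{strong} forces $q_m>0$.

\subsection{Main Theorem}
Unlike the Vlasov equation, the Boltzmann equation is not reversible. The singularity $\tau=\infty$ may lie in the future of the gas (a Big Crunch) or in its past (a Big Bang), and these are different problems. The precise form of the following statement is Theorem \ref{main}.

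\begin{thm}[main theorem (rough version)]\label{rough}
Let $D\ge3$ and fix a strongly sub-critical Kasner solution. If $q_m\le0$, assume that $F$ and the charges vanish.
\begin{enumerate}
\item \textbf{Big Crunch.} Let $m\ge0$ and let $\BB$ satisfy \eqref{kernel}. Every sufficiently small perturbation with $\mathring f\ge0$ develops into a solution with $f\ge0$ that ends in a Kasner-like curvature singularity.
\item \textbf{Big Bang.} Let $m>0$ and $q_m>0$. Suppose that $\BB$ decays like a large enough power of $s$, or that the background is isotropic and $\BB\le Cs^{1-\beta}$ for some $\beta>0$. Then the same conclusion holds toward the past, for small perturbations in which $\mathring f$ is comparable to a fixed polynomial weight.
\end{enumerate}
\end{thm}

\begin{rk}
For $\BB=0$ the two time directions are equivalent. Part 1 then gives stable Big Bang formation in the setting of \cite{AHS}, and extends it to massive charged particles and to higher dimensions. Our norm on the data differs from theirs: it requires more decay in $v$ and no regularity of $\sqrt{\mathring f}$. We do not enlarge the range \eqref{strong}, and we do not claim that it is necessary.
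\end{rk}

\begin{rk}
Let $D\ge10$. Take three exponents equal to $(1-\sqrt{21})/10$, seven equal to $(7+3\sqrt{21})/70$, and the rest zero; compare \cite{DHS,FRS}. Then $\Phi_0=0$ and $q_M+\dq<0.96$. Taking $\psi=F=0$, part 1 gives stable singularity formation for the pure Einstein--Boltzmann system.
\end{rk}

\begin{rk}\label{nofreeze}
Collisions need not die out in part 1. Take $m=0$, $\BB=s$, $F=0$, and spatially homogeneous data with $\mathring f\ne0$ even in $v$. The collision frequency per unit $\tau$ is then a positive constant, equal to $2\int\mathring f\,dv$. Every particle therefore has infinite optical depth.
\end{rk}

\begin{rk}
Part 2 needs some lower bound on $\mathring f$. If $\mathring f$ vanishes at a point where $Q^+(\mathring f,\mathring f)>0$, then $f$ becomes negative at once toward the past.
\end{rk}

\subsection{Main Difficulty and New Ingredients}

\subsubsection{The Collision Term Is Borderline}
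Remark \ref{nofreeze} shows that the collision frequency is small but does not decay. An energy estimate whose collision coefficient loses a factor $e^{c\tau}$, however small $c$ is, gives only a doubly exponential bound. Such losses arise with an $x$-independent weight, because the momentum distribution spreads at rates that depend on $x$. In \cite{AHS} the Vlasov field is estimated through $\sqrt f$, which solves the same equation as $f$. This is no longer true once particles collide.

\subsubsection{Control of the Boltzmann Field}
We use three devices.

First, the only momentum derivatives we use are the boosts $Z_I=v^0\pr_{v^I}$. By the classical Lorentz covariance of the collision operator (see \cite{AGS}), they obey a Leibniz rule with it, and $\BB$ is never differentiated. Each boost costs a factor $e^{\dq\,\tau}$. This is the loss per derivative found in \cite{AHS} for the fields $p\pr_p$. As in \cite{FU}, spatial and momentum derivatives receive different time weights.

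Second, we add a non-gravitating auxiliary gas. The total rescaled distribution $G$ is then strictly positive and still conserves particle number.

Third, we measure derivatives of the rescaled distributions $U$ relative to $G$, through
\[
\sum_{j=1}^{\kl}\iint\Big|\frac{\DD^jU}{G}\Big|^{2\kl/j}G\,dv\,dx .
\]
This is a higher-order analogue of the Fisher information, whose evolution under the homogeneous Boltzmann equation is a classical subject \cite{ABL,Villani}. The gain term in the equation for $G$ contributes with a good sign, and it absorbs the differentiated gain terms by convexity. With the exponents $2\kl/j$, every collision term is bounded by the energy times the number density, with no loss.

\subsubsection{Positivity Toward the Big Bang}
Toward the past the gain term has the wrong sign. We show that for soft kernels it is pointwise smaller than $f$ by an integrable factor. For rapidly decaying kernels this holds under arbitrarily strong anisotropy, because the collisions that matter are almost collinear.

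\subsubsection{Control of Spacetime Geometry}
The Fermi--Walker frame, the structure coefficients, and the coupling of lower-order ODE estimates to a singular top-order energy come from \cite{FRS}. We replace constant mean curvature time by a harmonic time function. Related hyperbolic foliations appear in \cite{BO,BOZ,FG}, and the last two papers also use the constraints to symmetrize the equations.

\subsection{Structure of the Paper}
\begin{itemize}
\item Section \ref{secprelim} contains the reduced equations and the basic facts on the collision operator.
\item Section \ref{secmain} gives the local theory, states the main theorem and reduces it to four intermediate results.
\item Section \ref{secfirst} collects consequences of the bootstrap assumption.
\item Sections \ref{seckin}--\ref{seccont} prove the intermediate results.
\item Section \ref{secphys} describes the singularity.
\end{itemize}

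\section{Preliminaries}\label{secprelim}

\subsection{Geometry Setup}
We work on $[0,\infty)\times\Tt^D$, with slices $\Sigma_\tau$, in the gauge
\[
\g=-n^2d\tau^2+g_{ij}dx^idx^j,\qquad\Box_\g\tau=0,\qquad n|_{\Sigma_0}=1 .
\]
The unit normal $e_0=n^{-1}\pr_\tau$ points toward the singularity. The spatial frame $e_I=e_I^i\pr_i$ is obtained on $\Sigma_0$ by the Gram--Schmidt process and is then Fermi--Walker transported. Thus
\begin{align*}
\D_{e_0}e_0&=(e_C\log n)e_C,&\D_{e_0}e_I&=(e_I\log n)e_0,\\
\D_{e_I}e_0&=-k_{IC}e_C,&\D_{e_I}e_J&=-k_{IJ}e_0+\gamma_{IJC}e_C .
\end{align*}
Repeated indices are summed, except those on the exponents $q_I$.

Momenta always satisfy $v^0>0$ in this frame. For a Big Bang this requires the reflection $v\mapsto-v$ of the physical momenta, which reverses the signs of the charges and of the collision term. We therefore multiply the right side of \eqref{Boltzmann} by a sign $\varsigma$, with
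\[
\varsigma=+1\ \text{ for a Big Crunch},\qquad\varsigma=-1\ \text{ for a Big Bang}.
\]

The rescaled variables are
\begin{gather*}
E_I=ne_I,\qquad K=nk,\qquad\Gamma=n\gamma,\qquad A_I=E_I\log n,\qquad h=nf,\\
\Phi=\pr_\tau\psi,\qquad\Psi_I=E_I\psi,\qquad\EE_I=nF_{0I},\qquad\HH_{IJ}=nF_{IJ}.
\end{gather*}
We also put
\begin{gather*}
\WW=(\Gamma,A,\Psi,\EE,\HH),\qquad Y_J=\Gamma_{CJC}+A_J,\\
\Kh=K-(\tr K)\mathrm{Id},\qquad\Kc=K-\diag(q_I),\qquad\check\Phi=\Phi-\Phi_0 .
\end{gather*}
For \eqref{Kasner}, the quantities $\Kc$, $\check\Phi$ and $\WW$ vanish.

\subsection{Main Reduced Equations}
A product $a*b$ denotes a bilinear expression with constant coefficients. The symbol $\mathcal S$ denotes a constant linear combination of the components of $n^2T$ and $n^2J$. The symbol $\PP$ denotes a polynomial in $\vh$ and $\ch/v^0$. Every $\PP$ is bounded, since charged particles are massive. The boosts $Z_I=v^0\pr_{v^I}$ satisfy
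\begin{equation}\label{Zalg}
Z_I\vh^J=\delta_{IJ}-\vh^I\vh^J,\qquad Z_I\frac1{v^0}=-\frac{\vh^I}{v^0},\qquad[Z_I,Z_J]=\vh^IZ_J-\vh^JZ_I .
\end{equation}
In particular $Z_I\PP=\PP$.

\begin{prop}\label{reduced}
Every solution in the above gauge satisfies
\begin{align}
\pr_\tau n&=-(\tr K)n,\qquad\pr_\tau E_I=\Kh_{IC}E_C,\label{eqE}\\
\pr_\tau K_{IJ}&=E_C\Gamma_{IJC}-E_IY_J+\WW*\WW+\mathcal S,\label{eqK}\\
\pr_\tau\Gamma_{IJL}&=E_LK_{IJ}-E_JK_{IL}+K*\WW,\label{eqGa}\\
\pr_\tau A_I&=\Kh_{IC}A_C-E_I\tr K,\label{eqA}\\
\pr_\tau Y_J&=-E_CK_{CJ}+(K,\Phi,\WW)*\WW+\mathcal S,\label{eqY}\\
\pr_\tau\Phi&=E_C\Psi_C+\WW*\WW,\qquad\pr_\tau\Psi_I=\Kh_{IC}\Psi_C+E_I\Phi,\label{eqpsi}\\
\pr_\tau\EE_I&=-K_{IC}\EE_C+E_C\HH_{CI}+\WW*\WW+\mathcal S,\label{eqel}\\
\pr_\tau\HH_{IJ}&=\Kh_{IC}\HH_{CJ}+K_{JC}\HH_{IC}+E_I\EE_J-E_J\EE_I+\WW*\WW .\label{eqmag}
\end{align}
Define $S_{IJL}$ by $[E_I,E_J]=S_{IJC}E_C$. Then $\Gamma$ is a linear combination of $S$ and $A$, and
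\begin{equation}\label{eqS}
\pr_\tau S_{IJL}=\Kh_{IC}S_{CJL}+\Kh_{JC}S_{ICL}-\Kh_{CL}S_{IJC}+E_I\Kh_{JL}-E_J\Kh_{IL}.
\end{equation}
The Boltzmann equation reads
\begin{equation}\label{eqh}
\LL h=\varsigma\big(Q^+(h,h)-Q^-(h,h)\big),
\end{equation}
where
\begin{gather*}
\LL=\TT+\tr K-\vh^IA_I,\qquad\TT=\pr_\tau+\vh^IE_I+V^IZ_I,\\
V^I=K_{IJ}\vh^J-A_I-\Gamma_{JLI}\vh^J\vh^L+\frac{\ch}{v^0}\big(\HH_{IJ}\vh^J-\EE_I\big).
\end{gather*}
\end{prop}

\begin{proof}
The condition $\Box_\g\tau=0$ says that $e_0\log n=-\tr k$, and the frame satisfies $e_0e_I^i=k_{IC}e_C^i$. This gives \eqref{eqE}. Commuting $\pr_\tau$ with $E_I$ gives \eqref{eqA} and the equation for $\Psi$. Differentiating $[E_I,E_J]=S_{IJC}E_C$ gives \eqref{eqS}. The relation between $\Gamma$, $S$ and $A$ is the Koszul formula.

Write $a_I=e_I\log n$. The Gauss, Codazzi and second variation equations give
\begin{align*}
e_0k_{IJ}&=e_C\gamma_{IJC}-e_I(\gamma_{CJC}+a_J)+(\tr k)k_{IJ}-\Ric_{IJ}+(\gamma,a)*(\gamma,a),\\
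e_0\gamma_{IJL}&=e_Lk_{IJ}-e_Jk_{IL}+k*(\gamma,a),\\
e_Ck_{CJ}-e_J\tr k&=k*\gamma-\Ric_{0J}.
\end{align*}
Equations \eqref{fields} give, up to terms of the form $(\gamma,a)*(e_I\psi,F)$,
\begin{align*}
e_0e_0\psi&=e_Ce_C\psi+(\tr k)e_0\psi,\\
e_0F_{0I}&=e_CF_{CI}+(\tr k)F_{0I}-k_{IC}F_{0C}+J_I,\\
e_0F_{IJ}&=e_IF_{0J}-e_JF_{0I}+k_{IC}F_{CJ}+k_{JC}F_{IC}.
\end{align*}
Multiply these equations by $n^2$, and use
\[
n^2e_0\phi=(\pr_\tau+\tr K)(n\phi),\qquad n^2e_I\phi=(E_I-A_I)(n\phi).
\]
By \eqref{Einstein}, $n^2\Ric_{IJ}=\WW*\WW+\mathcal S$ and $n^2\Ric_{0J}=(\Phi,\WW)*\WW+\mathcal S$. We obtain \eqref{eqK}, \eqref{eqGa} and \eqref{eqpsi}--\eqref{eqmag}. Next, \eqref{eqGa} and \eqref{eqA} give
\[
\pr_\tau Y_J=-E_CK_{CJ}+2(E_CK_{CJ}-E_J\tr K)+K*\WW ,
\]
and the momentum constraint turns this into \eqref{eqY}.

Finally, particles move according to $dx^i/d\tau=\vh^IE_I^i$ and $dv^I/d\tau=v^0V^I$. Hence $\TT=(n/v^0)X$. Since $\TT\log n=\vh^IA_I-\tr K$, equation \eqref{eqh} follows.
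\end{proof}

Note that $\pr_{v^I}(v^0V^I)=\tr K+\WW*\PP$. So for any $\phi$ that decays in $v$,
\begin{equation}\label{div}
\int\LL\phi\,dv=\pr_\tau\int\phi\,dv+E_I\int\vh^I\phi\,dv+\int(\WW*\PP)\phi\,dv .
\end{equation}

\subsection{The Collision Operator}
We have
\begin{equation}\label{sbound}
2v^0u^0(1-\vh\cdot\hat u)\le s\le8v^0u^0 .
\end{equation}
The measure $\BB\,d\omega\,du\,dv/(v^0u^0)$ is invariant under the exchange of the two particles, and under the exchange of incoming and outgoing momenta. Together with \eqref{kernel}, this gives
\begin{equation}\label{number}
\int Q^+(f,h)\,dv=\int f\nu[h]\,dv=\int h\nu[f]\,dv,\qquad|\nu[h]|\le8C_\BB\int|h|\,dv .
\end{equation}
The same symmetries give $\D^\mu J_\mu=0$ and $\D^\mu T_{\mu\nu}=F_{\nu\alpha}J^\alpha$ for solutions of \eqref{Boltzmann}.

The operators $v^0Q^\pm$ commute with Lorentz transformations, and the $Z_I$ generate the boosts. By \eqref{Zalg},
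\begin{equation}\label{Leibniz}
Z_IQ^\pm(f,h)=Q^\pm(Z_If,h)+Q^\pm(f,Z_Ih)-\vh^IQ^\pm(f,h).
\end{equation}

\begin{lem}\label{measure}
Fix $v$, and let $R,r,s_0>0$.
\begin{enumerate}
\item The set $\{u:u^0\le R,\ s\le s_0\}$ has $du/u^0$-measure $\les(s_0R/v^0)^{\frac{D-1}2}$.
\item Let $\Omega_{R,r}$ be the set of $(u,\omega)$ with $R\le P^0<2R$ and $r\le\min(v'^0,u'^0)<2r$. On this set $s\les rR$, and its $d\omega\,du/u^0$-measure is $\les r^{D-1}(R/v^0)^{\frac{D-1}2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\vartheta$ be the angle between $v$ and $u$. By \eqref{sbound}, $s\gtrsim v^0u^0\vartheta^2$. The measure in part 1 is therefore
\[
\les\int_0^R\frac{|u|^{D-1}}{u^0}\Big(\frac{s_0}{v^0u^0}\Big)^{\frac{D-1}2}d|u|\les\Big(\frac{s_0R}{v^0}\Big)^{\frac{D-1}2}.
\]
For part 2, let $\vec P=v+u$ be the spatial part of $P$. Boosting from the center of momentum frame gives $\omega^0=s^{-1/2}|\vec P|\cos\varphi$, where $\varphi$ is a polar angle on the sphere. Hence
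\[
\min(v'^0,u'^0)\ge\tfrac12\big(P^0-|\vec P||\cos\varphi|\big)\ge\max\Big\{\frac s{4P^0},\ \frac{P^0}2(1-|\cos\varphi|)\Big\}.
\]
So $s\les rR$, and $\omega$ lies in two caps of total measure $\les(r/R)^{(D-1)/2}$. Now apply part 1.
\end{proof}

For $b>D$, define
\[
M=(1+v^0)^{-b},\qquad\|f\|_M=\sup\frac{|f|}M,\qquad\|f\|_\sharp=\sum_{R\in2^{\mathbb Z}}R^D\sup_{R\le v^0<2R}|f| .
\]
If $f$ depends on $x$, the suprema are also taken over $x$. Note that $\|f\|_\sharp\les\|f\|_M$, and that any product of boosts applied to $M$ is $O(M)$.

\begin{lem}\label{pointwise}
We have $\|Q^+(f,h)\|_M\les\|f\|_M\|h\|_\sharp+\|f\|_\sharp\|h\|_M$. In particular, $Q^+(M,M)\les M$.
\end{lem}

\begin{proof}
Call the more energetic of $v',u'$ the fast particle. Its energy lies in $[P^0/2,P^0]$.

Let $v^0\le1$, so that $M(v)\approx1$. Use $\BB\les v^0u^0$, and bound the factor at the slow particle by its norm $\|\cdot\|_M$. The set of $u$ with $R\le P^0<2R$ has volume $\les R^D$. Summing over dyadic $R$ produces the norm $\|\cdot\|_\sharp$ of the other factor.

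Let $v^0\ge1$. Bound the factor at the fast particle, say $f$, by $C\|f\|_MR^{-b}$. By \eqref{kernel} and Lemma \ref{measure}, the set $\Omega_{R,r}$ contributes at most
\[
C\|f\|_M\,R^{-b}\Big(\frac R{v^0}\Big)^{\frac{D+1}2}\;r^D\sup_{r\le u'^0<2r}|h(u')| .
\]
Sum over dyadic $r$ and over dyadic $R\ge v^0/2$.
\end{proof}

\section{Main Theorem}\label{secmain}

\subsection{Choice of Parameters}
Fix $\si>0$ such that $q_M+\dq\le1-10\si$. If $q_m>0$, require also that $q_m\ge10\si$. Put
\[
\la_0=\dq+\si,\qquad\la=\dq+2\si,\qquad\text{so that}\quad1-q_M\ge\la+8\si .
\]
Let $C_0=C_0(D)$ be the constant in \eqref{top} below. Choose an integer $\kl$, and the exponent $b$ of the weight $M$, by
\begin{equation}\label{parameters}
\kl\ge3D/\si,\qquad(\kl-1)\la\ge C_0+2,\qquad b=2\kl+D+1 .
\end{equation}
These parameters depend only on $D$ and the exponents.

Constants in $\les$ may depend on these parameters and on the fixed constants in the hypotheses of Theorem \ref{main}. They do not depend on $\tau$, $\ep$ or $\ep_0$. We take the bootstrap constant $\ep$ small, and then the size of the data $\ep_0\ll\ep$.

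\subsection{The Auxiliary Distribution}
If $\varsigma=+1$, let $h_\circ=nf_\circ$ solve
\begin{equation}\label{aux}
\LL h_\circ=Q^+(h,h_\circ)+Q^+(h_\circ,h)+Q^+(h_\circ,h_\circ)-\big(2\nu[h]+\nu[h_\circ]\big)h_\circ,\qquad h_\circ|_{\Sigma_0}=\ep_0M .
\end{equation}
If $\varsigma=-1$, let $h_\circ=0$. The function $h_\circ$ does not enter \eqref{Einstein}--\eqref{Boltzmann}. We write
\[
U=(h,h_\circ),\qquad G=h+h_\circ .
\]
By \eqref{number}, in both cases
\begin{equation}\label{conserve}
\int\LL G\,dv=0 .
\end{equation}

\subsection{Fundamental Norms}
Let $\sE=e^{\si\tau}(E_I^i)$ and $\sn=e^{(q_M+2\si)\tau}n$, and put $\U=(K,\Phi,\WW,\sE,\sn)$. We use the positive definite quadratic form
\[
|\U|^2=|K|^2+\tfrac12|\Gamma|^2+|Y|^2+\Phi^2+|\Psi|^2+|\EE|^2+\tfrac12|\HH|^2+|\sE|^2+\sn^2 .
\]
The array of spatial coordinate derivatives of order $j$ is denoted by $\pr^j$. Norms in $x$ are taken with respect to $dx$. The lower-order and top-order norms are
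\begin{align*}
\Ll(\tau)&=\|(\Kc,\check\Phi)\|_{W^{1,\infty}}+e^{\si\tau}\|\WW\|_{W^{1,\infty}}+\|\pr(\sE,\sn)\|_{L^\infty},\\
\Hh(\tau)&=e^{-(\kl-1)\la\tau}\|\pr^\kl\U\|_{L^2}.
\end{align*}

A \emph{word} $w=(\alpha,\bI)$ consists of a multi-index $\alpha$ and a string $\bI=(I_1,\dots,I_l)$. Its length is $|w|=|\alpha|+l$. We put
\[
Z^\bI=Z_{I_1}\cdots Z_{I_l},\qquad\DD^w=e^{-(|\alpha|\la+l\la_0)\tau}\pr^\alpha Z^\bI,\qquad\varpi=e^{-(q_M+\si)\tau}(1+v^0).
\]
When $G>0$, define $\Theta\ge1$ and the moments $\rho_j$ by
\begin{equation}\label{Theta}
\Theta^{2\kl}=1+\varpi^{2\kl}+\sum_{1\le|w|\le\kl}\ \sum_{\phi\in\{h,h_\circ\}}\Big|\frac{\DD^w\phi}G\Big|^{2\kl/|w|},\qquad\rho_j(\tau,x)=\int\Theta^jG\,dv .
\end{equation}
The kinetic norm is
\[
\Kk(\tau)=\|\rho_0\|_{L^\infty}+\MM(\tau),\qquad\MM(\tau)=\int\rho_{2\kl}\,dx .
\]
If $h,h_\circ\ge0$, then
\begin{equation}\label{dominate}
\varpi\le\Theta,\qquad|\DD^wU|\les\Theta^{|w|}G\quad\text{for }0\le|w|\le\kl .
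\end{equation}

\subsection{Local Well-Posedness}
We call data or a solution \emph{regular} if the metric and the fields are smooth, and every $\|\pr^\alpha Z^\bI(f,f_\circ)\|_M$ is finite, locally uniformly in $\tau$. This does not depend on the choice of smooth frame and coordinates. Let
\[
\|f\|_{\mathcal X^j}^2=\sum_{|(\alpha,\bI)|\le j}\iint|\pr^\alpha Z^\bI f|^2M^{-1}dv\,dx .
\]

\begin{prop}\label{local}
Regular data on $\Sigma_{\tau_0}$, together with a smooth initial lapse $n>0$, launch a unique regular solution in our gauge on some interval $[\tau_0,\tau_0+\delta]$. A lower bound for $\delta$ depends only on upper bounds for
\begin{equation}\label{criterion}
\|(g,n)\|_{H^\kl},\quad\|(g^{-1},n^{-1})\|_{L^\infty},\quad\|(k,e_0\psi,d\psi,F)\|_{H^{\kl-1}},\quad\|(f,f_\circ)\|_{\mathcal X^{\kl-1}},\quad\|(f,f_\circ)\|_M .
\end{equation}
If $\varsigma=+1$, the non-negativity of $(f,f_\circ)$ is preserved.
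\end{prop}

\begin{proof}
We use the classical wave gauge argument, for which see \cite{Ringstrom}, and supply the kinetic estimates that it needs.

Take wave coordinates $(\tau,y)$ that agree with $(\tau_0,x)$ on the initial slice, with initial lapse $n$ and zero initial shift. Express $F$ and the momenta in the orthonormal frame made of the unit normal and the Gram--Schmidt frame of the $\pr_{y^i}$. Then $\g$ and $\psi$ solve wave equations, and $F$ solves a symmetric hyperbolic system. Each $\phi\in\{f,f_\circ\}$ solves
\[
\pr_\tau\phi+c_1^i\pr_i\phi+c_2^IZ_I\phi=c_3\,\mathcal Q .
\]
Here $\mathcal Q$ is a linear combination of the terms $Q^\pm$ applied to $f$ and $f_\circ$. The coefficients are finite sums of polynomials $\PP$ times smooth functions of $(\g,\pr\g,F)$, and $c_3>0$.

The transport field has bounded divergence and bounded derivative of $\log M$. By \eqref{Zalg}, the usual $H^j$ estimate for transport equations thus holds in $\mathcal X^j$, with coefficients in $H^j$. Since $b>D+2$, the Cauchy--Schwarz inequality gives $\|(T,J)\|_{H^j}\les\|f\|_{\mathcal X^j}$. It also gives
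\[
|Q^+(f,h)|^2\le Q^+(M,M)\,Q^+(f^2/M,h^2/M).
\]
By Lemma \ref{pointwise} and \eqref{number}, at each point $x$,
\[
\int\frac{|Q^\pm(f,h)|^2}M\,dv\les\int\frac{f^2}M\,dv\int\frac{h^2}M\,dv .
\]
Combining this with \eqref{Leibniz} and the Sobolev embedding in $x$, we get
\[
\|Q^\pm(f,h)\|_{\mathcal X^j}\les\|f\|_{\mathcal X^j}\|h\|_{\mathcal X^{\lfloor j/2\rfloor+D}}+\|f\|_{\mathcal X^{\lfloor j/2\rfloor+D}}\|h\|_{\mathcal X^j}.
\]

Now iterate. At each step, take the coefficients, the sources, the gain terms and the collision frequencies from the previous iterate. For $\varsigma=+1$ this scheme preserves non-negativity. The estimates above and Lemma \ref{pointwise} bound the iterates in the norms \eqref{criterion}, for a time that depends only on these norms. The iterates contract in $H^1$ for $(\g,\psi)$, in $L^2$ for $(\pr_\tau\g,\pr_\tau\psi,F)$, and in $\mathcal X^0$ for $(f,f_\circ)$. The same difference estimate proves uniqueness.

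At every higher order, the Sobolev estimates are linear in the highest norm. By \eqref{Leibniz} and Lemma \ref{pointwise}, so are the estimates along characteristics for $\|\pr^\alpha Z^\bI\phi\|_M$. Induction on the order, applied to the iterates, shows that the limit is regular on the same interval.

The Maxwell constraints propagate because $\D^\mu J_\mu=0$. The total stress tensor is then divergence free, so the Bianchi identity propagates the wave gauge. In particular $\Box_\g\tau=0$. The transported coordinates and the Fermi--Walker frame are obtained by solving smooth ODEs along the normal lines.
\end{proof}

\subsection{Statement of the Main Theorem}
\begin{thm}\label{main}
Let $D\ge3$, and assume \eqref{kernel} and \eqref{strong}. If $q_m\le0$, assume that $\mathring F$ and the charges vanish. Consider regular initial data on $\Sigma_0$ with $\mathring f\ge0$ and
\begin{equation}\label{data}
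\|\mathring g-\delta\|_{H^{\kl+1}}+\big\|\big(\mathring k-\diag(q_I),\,d\mathring\psi,\,\mathring\phi-\Phi_0,\,\mathring F\big)\big\|_{H^\kl}+\max_{|(\alpha,\bI)|\le\kl}\|\pr^\alpha Z^\bI\mathring f\|_M\le\ep_0 .
\end{equation}
Assume one of the following.
\begin{itemize}
\item[\textup{(C)}] $\varsigma=+1$.
\item[\textup{(B)}] $\varsigma=-1$, $m>0$, $q_m>0$, and $\mathring f\ge c_0\ep_0M$ for a fixed $c_0>0$. In addition, either
\begin{itemize}
\item[\textup{(B1)}] $\BB\le C_\BB(1+s)^{-b/2-D}$, or
\item[\textup{(B2)}] $q_I=1/D$ for all $I$, and $\BB\le C_\BB s^{1-\beta}$ for a fixed $\beta\in(0,1]$.
\end{itemize}
\end{itemize}
If $\ep_0$ is sufficiently small, there is a unique regular solution on $[0,\infty)\times\Tt^D$. It satisfies $f\ge0$ and
\begin{equation}\label{final}
\Ll(\tau)+\Hh(\tau)+\Kk(\tau)\les\ep_0\qquad\text{for all }\tau\ge0 .
\end{equation}
\end{thm}

\begin{rk}
There are many such data without symmetry. Let $\mathring f$ be small and even in $v$, with zero charge density, and let $\mathring\psi=\mathring F=0$. If $\Phi_0\ne0$, take $\mathring g=\delta$, $\mathring k=\diag(q_I)$ and $\mathring\phi^2=\Phi_0^2-2T_{00}$. If $\Phi_0=0$, take $\mathring\phi=0$ and use the conformal method with mean curvature $1$. The linearized Lichnerowicz operator is then $-\Delta$ plus a positive constant, so the implicit function theorem applies.
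\end{rk}

\subsection{Bootstrap Assumptions and Main Intermediate Results}
Assume the hypotheses of Theorem \ref{main}. Suppose that a regular solution exists on $[0,\tau_*)$ and that, at each time in this interval,
\begin{equation}\label{boot}
\inf_{x,v}\frac GM>0,\qquad\Ll+\Hh+\Kk\le\ep .
\end{equation}
Then $h,h_\circ\ge0$ in both cases. The following statements hold on $[0,\tau_*)$.

\begin{thm}\label{M1}
We have
\begin{equation}\label{structure}
|\LL G-Q^+(G,G)|\les\ep G .
\end{equation}
\end{thm}

\begin{thm}\label{M2}
We have $\Kk\les\ep_0$.
\end{thm}

\begin{thm}\label{M3}
We have $\Hh+\Ll\les\ep_0$.
\end{thm}

\begin{thm}\label{M4}
If $\tau_*<\infty$, the quantities \eqref{criterion} and $\sup M/G$ are bounded on $[0,\tau_*)$.
\end{thm}

\subsection{Proof of the Main Theorem}
On $\Sigma_0$ we have $G\approx\ep_0M$. By \eqref{data}, it follows that $\Theta\les1+v^0$ there. Since $b>2\kl+D$, we get $(\Ll+\Hh+\Kk)(0)\les\ep_0$.

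Let $\tau_*$ be maximal such that a regular solution satisfying \eqref{boot} exists on $[0,\tau_*)$. Proposition \ref{local} gives $\tau_*>0$. Theorems \ref{M2} and \ref{M3} give \eqref{final} on $[0,\tau_*)$.

Suppose that $\tau_*<\infty$. By Theorem \ref{M4}, we can apply Proposition \ref{local} at a time close to $\tau_*$ and extend the solution past $\tau_*$. For a regular solution $|\pr_\tau G|\les M$ locally in time, so $\inf G/M$ stays positive slightly beyond $\tau_*$. The norms are continuous in $\tau$ and $\ep_0\ll\ep$, so \eqref{boot} persists. This contradicts maximality. Hence $\tau_*=\infty$. \qed

\section{First Consequences of Bootstrap Assumptions}\label{secfirst}

\subsection{Decay of the Frame and the Lapse}
\begin{lem}\label{frame}
We have $|\sE|\le2\sqrt D$, $\sn\le1$, and
\[
\|(\sE,\sn)\|_{W^{1,\infty}}\les e^{-(\la+5\si)\tau},\qquad\|\pr(\sE,\sn)\|_{L^\infty}\les\ep_0+\sup_{[0,\tau]}\|\pr K\|_{L^\infty}.
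\]
\end{lem}

\begin{proof}
By \eqref{eqE},
\[
\pr_\tau\sE=(\Kh+\si)\sE,\qquad\pr_\tau\sn=(q_M+2\si-\tr K)\sn .
\]
Both coefficients are symmetric. They are bounded above by $q_M-1+2\si+C\ep\le-\la-\frac{11}2\si$. This gives the undifferentiated bounds. Differentiating once and using Duhamel's formula,
\[
|\pr(\sE,\sn)|\les\Big(\ep_0+\tau\sup_{[0,\tau]}\|\pr K\|_{L^\infty}\Big)e^{-(\la+\frac{11}2\si)\tau}.\qedhere
\]
\end{proof}

\subsection{Interpolation Inequalities}
Put $\GG_i=e^{-(i-1)\la\tau}|\pr^i\U|$, so that $\|\GG_\kl\|_{L^2}=\Hh$.

\begin{lem}\label{interp}
For $1\le i\le\kl-1$,
\[
\|\GG_i\|_{L^{2\kl/(i-1)}}+\|\GG_2\|_{L^\infty}\les e^{\si\tau/2}(\Ll+\Hh).
\]
\end{lem}

\begin{proof}
We have $\|\pr\U\|_{L^\infty}\les\Ll$, which is the case $i=1$. For $i\ge2$, the Gagliardo--Nirenberg inequality gives
\[
\|\pr^i\U\|_{L^r}\les\|\pr\U\|_{L^\infty}^{1-\theta}\|\pr^\kl\U\|_{L^2}^\theta+\|\pr\U\|_{L^\infty},\qquad\theta=\frac{i-1-D/r}{\kl-1-D/2}.
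\]
Take $r=2\kl/(i-1)$, or $(i,r)=(2,\infty)$. In both cases $\theta<1$ and
\[
0\le\theta(\kl-1)-(i-1)\le\frac{D/2}{\kl-1-D/2}\le\frac D\kl\le\frac\si2 .
\]
Since $\la<1$, the claim follows.
\end{proof}

Next, define
\[
\Theta_1^2=1+\varpi^2+\sum_{|w|=1}\frac{|\DD^wU|^2}{G^2},\qquad\xi=\int\Theta_1^2G\,dv .
\]
Write $\mathcal S=\sn\RR$. Then $\RR$ is a linear combination of integrals $e^{-(q_M+2\si)\tau}\int\mathsf w(v)h\,dv$ with $|\mathsf w|\les1+v^0$.

\begin{lem}\label{moments}
We have $\|\xi\|_{L^\infty}\les e^{\si\tau/2}\Kk$. Moreover,
\[
\|\RR\|_{L^\infty}\les\Kk,\qquad\|\pr\RR\|_{L^\infty}\les e^{\la\tau}\Kk,\qquad\|\pr^\kl\RR\|_{L^2}\les e^{\kl\la\tau}\Kk .
\]
\end{lem}

\begin{proof}
By \eqref{dominate}, $\xi\les\rho_3$ and $|\pr\xi|\les e^{\la\tau}\rho_3$. H\"older's inequality for the measure $G\,dv$ gives
\begin{equation}\label{Holder}
\rho_j\le\rho_0^{1-j/2\kl}\rho_{2\kl}^{\,j/2\kl},\qquad0\le j\le2\kl .
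\end{equation}
So $\|\rho_3\|_{L^r}\le\Kk$ for $r=2\kl/3$. Since $D/r\le\si/2$,
\[
\|\xi\|_{L^\infty}\les\|\xi\|_{L^r}^{1-D/r}\|\xi\|_{W^{1,r}}^{D/r}\les e^{\si\tau/2}\Kk .
\]
Finally, $|\pr^j\RR|\les e^{-\si\tau}\int\varpi|\pr^jh|\,dv$. For $j\le1$ this is $\les e^{(j\la-\si)\tau}\xi$. For $j=\kl$ it is $\les e^{(\kl\la-\si)\tau}\xi^{1/2}\rho_{2\kl}^{1/2}$.
\end{proof}

\subsection{Commutation Formulae}
Write $|U|_j=\max_{|w|\le j}|\DD^wU|$.

\begin{lem}\label{commute}
Let $1\le j=|w|\le\kl$. Then
\[
\LL\DD^wU=\DD^w\LL U-\kappa_w\DD^wU+\mathrm{Err}_w ,
\]
where $\kappa_w=\kappa_w(v)\ge j\si$ and
\begin{equation}\label{err}
|\mathrm{Err}_w|\les(\ep+e^{-\si\tau})|U|_j+e^{-\si\tau}\sum_{i=1}^j\GG_i\,|U|_{j-i+1}.
\end{equation}
\end{lem}

\begin{proof}
Let $w=(\alpha,\bI)$ with $\bI=(I_1,\dots,I_l)$. Decompose
\[
\LL=\LL_0+\vh^IE_I+\check V^IZ_I+\check c,\qquad\LL_0=\pr_\tau+\sum_Iq_Iv^I\pr_{v^I}+1,
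\]
where $\check V^I$ and $\check c$ have the form $(\Kc,\WW)*\PP$. We treat the terms in turn.

\emph{The operator $\LL_0$.} Let $\mathfrak q=\sum_Iq_I(\vh^I)^2\le q_M$. A direct computation gives
\[
\LL_0Z_J=Z_J\LL_0+(\mathfrak q-q_J)Z_J .
\]
Including the derivative of the time weight, we obtain the term $-\kappa_w\DD^wU$ with
\[
\kappa_w=|\alpha|\la+\sum_{a=1}^l(\la_0-\mathfrak q+q_{I_a})\ge j\si .
\]
In the remaining terms a boost falls on $\mathfrak q$. They carry a spare factor $e^{-\la_0\tau}\le e^{-\si\tau}$.

\emph{The operator $\vh^IE_I$.} If no spatial derivative falls on $E$, then at least one boost falls on $\vh$. The resulting term is $\les|E|e^{(\la-\la_0)\tau}|U|_j$, which is $\les e^{-\si\tau}|U|_j$ by Lemma \ref{frame}. If $i\ge1$ spatial derivatives fall on $E$, the term is
\[
\les e^{-(i-1)\la\tau}|\pr^iE|\,|U|_{j-i+1}\les e^{-\si\tau}\GG_i|U|_{j-i+1}.
\]

\emph{The operator $\check V^IZ_I+\check c$.} Suppose that no spatial derivative falls on the coefficients. By \eqref{Zalg}, the commutator then contains at most $l$ boosts, and it is $\les\ep|U|_j$. If $i\ge1$ spatial derivatives fall on the coefficients, there are at most $l+1$ boosts. The term is then
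\[
\les e^{(\la_0-i\la)\tau}|\pr^i\U|\,|U|_{j-i+1}=e^{-\si\tau}\GG_i|U|_{j-i+1}.\qedhere
\]
\end{proof}

\section{Estimates for the Boltzmann Field}\label{seckin}

\subsection{Positivity and Proof of Theorem \ref{M1}}\label{secpos}
In case (C), adding \eqref{eqh} and \eqref{aux} gives
\[
\LL G-Q^+(G,G)=-\nu[h]h-\big(2\nu[h]+\nu[h_\circ]\big)h_\circ .
\]
The collision frequencies are $\les\rho_0\le\ep$ by \eqref{number}. This proves \eqref{structure}.

For the rest of this subsection we consider case (B). Let $\Pi$ be the inverse of the matrix $e=(e_I^i)$. Then $p=\Pi v$ is the coordinate covector of the momentum. Put
\[
M_\Pi=(1+|\Pi v|)^{-b}.
\]
Since $\pr_\tau\Pi=-\Pi K$, we have
\begin{equation}\label{Pi}
\|\Pi\|\les e^{-(q_m-\si)\tau}\le e^{-9\si\tau},\qquad\det\Pi\approx n\le1 .
\end{equation}

\begin{lem}\label{free}
We have $|\TT\log M_\Pi|\les e^{-\si\tau}$.
\end{lem}

\begin{proof}
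In Hamiltonian form, the characteristics satisfy
\[
\frac{dp_i}{d\tau}=-\pr_i\Big(n\sqrt{m^2+|ep|^2}\Big)+\ch\big(\Pi(\HH\vh-\EE)\big)_i ,
\]
where $\pr_i$ is taken at fixed $p$. By \eqref{eqE}, $|\pr\log n|\les\tau$. Since $ne=E$, the first term is
\[
\les m|\pr n|+(\tau|E|+|\pr E|)|p| .
\]
Lemma \ref{frame}, \eqref{Pi} and \eqref{boot} now give $|dp/d\tau|\les e^{-\si\tau}(1+|p|)$.
\end{proof}

\begin{lem}\label{freeze}
There is $c>0$ such that
\[
nQ^+(M_\Pi,M_\Pi)\les e^{-c\tau}M_\Pi,\qquad n\nu[M_\Pi]\les e^{-c\tau}.
\]
\end{lem}

\begin{proof}
\emph{Case \textup{(B1)}.} Let $\ell=\|\Pi\|$. Since $v^0\ge m$ and $u^0\ge|\Pi u|/\ell$, a change of variables gives
\begin{equation}\label{loss}
\frac n{v^0}\int M_\Pi(u)\frac{du}{u^0}\les\frac{n\ell}{\det\Pi}\int\frac{dp}{|p|(1+|p|)^b}\les\ell .
\end{equation}
As $\BB$ is bounded, this proves the estimate for $\nu$.

For the gain term, conservation of momentum gives
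\[
M_\Pi(v')M_\Pi(u')\le(1+|\Pi\vec P|)^{-b}.
\]
If $|\Pi v|\le1$, the right side is $\les M_\Pi(u)$, and $M_\Pi(v)\approx1$. So \eqref{loss} applies again.

Now let $|\Pi v|\ge1$. By \eqref{sbound}, $|\vh-\hat u|^2\le s/(v^0u^0)$. Therefore
\[
\Big|v-\frac{v^0}{P^0}\vec P\Big|=\frac{v^0u^0}{P^0}|\vh-\hat u|\le\Big(\frac{v^0}{P^0}\Big)^{1/2}\sqrt s .
\]
Applying $\Pi$ and using $\ell\les1$, we find
\[
|\Pi v|\les(v^0/P^0)^{1/2}(1+s)^{1/2}(1+|\Pi\vec P|).
\]
Hence, by (B1) and part 1 of Lemma \ref{measure},
\begin{align*}
\frac{Q^+(M_\Pi,M_\Pi)}{M_\Pi}&\les\frac1{v^0}\int(1+s)^{-D}\Big(\frac{v^0}{P^0}\Big)^{b/2}\frac{du}{u^0}\\
&\les\frac1{v^0}\sum_{s_0\ge1}\ \sum_{R\ge v^0/2}s_0^{-D}\Big(\frac{v^0}R\Big)^{b/2}\Big(\frac{s_0R}{v^0}\Big)^{\frac{D-1}2}\les\frac1{v^0},
\end{align*}
where the sums are dyadic. Finally, $1/v^0\le\ell/|\Pi v|\le\ell$. By \eqref{Pi}, the lemma holds with $c=9\si$.

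\emph{Case \textup{(B2)}.} Let $\ell=e^{-\tau/D}$ and $M_\ell=(1+\ell v^0)^{-b}$. We claim that
\begin{equation}\label{iso}
\nu[M_\ell]\les\ell^{\beta-D},\qquad Q^+(M_\ell,M_\ell)\les\ell^{\beta-D}M_\ell .
\end{equation}
Since $v^0\ge m$, we have $\BB/(v^0u^0)\les(u^0)^{-\beta}$. This gives the first bound. It also gives the second when $\ell v^0\le1$, because $M_\ell(v')M_\ell(u')\le M_\ell(u)$. When $\ell v^0\ge1$, Lemma \ref{measure} shows that $\Omega_{R,r}$ contributes at most
\[
C\,R^{-\beta}\Big(\frac R{v^0}\Big)^{\frac{D+1}2}(\ell R)^{-b}\;r^{D-\beta}(1+\ell r)^{-b}.
\]
Summing over dyadic $r$ and dyadic $R\ge v^0/2\ge1/2$ proves \eqref{iso}.

Now $K=\frac1D\mathrm{Id}+O(\ep)$. So $M_\Pi/M_\ell$, its inverse, and $n/\ell^D$ are all $\les e^{C\ep\tau}$. For small $\ep$, the lemma follows with $c=\beta/(2D)$.
\end{proof}

\begin{prop}\label{positive}
In case \textup{(B)}, $f\approx\ep_0M_\Pi$ on $[0,\tau_*)$.
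\end{prop}

\begin{proof}
Suppose that $|\log(f/\ep_0M_\Pi)|\le a$ on some initial time interval. Since
\[
\TT f=-nQ^+(f,f)+n\nu[f]f,
\]
Lemma \ref{freeze} gives $|\TT\log f|\les e^{3a}\ep_0e^{-c\tau}$ there. Integrate along characteristics, using Lemma \ref{free} and the bounds on $\mathring f$. We obtain
\[
|\log(f/\ep_0M_\Pi)|\le C_1+Ce^{3a}\ep_0 ,
\]
with $C_1$ independent of $a$. Choose $a=C_1+1$, and then $\ep_0$ small. The assumed bound is strictly improved, so by continuity it holds on $[0,\tau_*)$.
\end{proof}

Proposition \ref{positive} and Lemma \ref{freeze} give $Q^+(h,h)\les\ep_0h$. In case (B) we have $G=h$, and so
\[
|\LL G-Q^+(G,G)|=\big|{-2Q^+(h,h)}+\nu[h]h\big|\les\ep G .
\]
This completes the proof of Theorem \ref{M1}.

\subsection{The Energy Inequality}
From now on the two cases are treated together. On compact subintervals of $[0,\tau_*)$, regularity and \eqref{boot} show that all the ratios $\DD^wU/G$ are bounded. Since $b>2\kl+D$, the integrations below are justified.

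\begin{prop}\label{energy}
We have
\[
\frac{d\MM}{d\tau}\le-\kl\si\MM+C\|\rho_0\|_{L^\infty}+Ce^{-\si\tau/2}\Kk .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the basic identity.} Fix $\phi\in\{h,h_\circ\}$ and a word $w$ of length $j\in[1,\kl]$. Put
\[
y=\frac{\DD^w\phi}G,\qquad r=\frac{2\kl}j\ge2 .
\]
The function $|y|^rG$ is homogeneous of degree one in $(\DD^w\phi,G)$. Hence
\[
\LL(|y|^rG)=r|y|^{r-2}y\,\LL\DD^w\phi-(r-1)|y|^r\LL G .
\]
Apply Lemma \ref{commute} and \eqref{structure}. As $r\kappa_w\ge2\kl\si$, we get
\begin{equation}\label{basic}
\begin{split}
\LL(|y|^rG)\le{}&-(2\kl\si-C\ep)|y|^rG+r|y|^{r-1}|\mathrm{Err}_w|\\
&+r|y|^{r-1}|\DD^w\LL\phi|-(r-1)|y|^rQ^+(G,G).
\end{split}
\end{equation}

\emph{Step 2: the collision terms.} The function $\LL\phi$ is a linear combination of terms $Q^\pm(\phi_1,\phi_2)$ with $\phi_1,\phi_2\in\{h,h_\circ\}$. By \eqref{Leibniz} and \eqref{Zalg}, $\DD^w\LL\phi$ is a sum of bounded multiples of
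\[
Q^\pm(\DD^{w_1}\phi_1,\DD^{w_2}\phi_2),\qquad|w_1|+|w_2|\le j .
\]
Use \eqref{dominate}, together with $a_1^{j_1}a_2^{j_2}\le a_1^j+a_2^j$ for $a_1,a_2\ge1$ and $j_1+j_2\le j$. This gives
\[
|\DD^w\LL\phi|\le\iint\frac\BB{v^0u^0}\,z\,G(v')G(u')\,d\omega\,du+C(\Theta^j\rho_0+\rho_j)G,
\]
where $z=C\big(\Theta(v')^j+\Theta(u')^j\big)$.

The last term of \eqref{basic} is an integral against the same measure as $z$. Under this integral we apply Young's inequality
\[
r|y|^{r-1}z-(r-1)|y|^r\le z^r .
\]
Since $jr=2\kl$ and $|y|\le\Theta^j$, the second line of \eqref{basic} is at most
\[
C\Big(Q^+(\Theta^{2\kl}G,G)+Q^+(G,\Theta^{2\kl}G)+\Theta^{2\kl}\rho_0G+\Theta^{2\kl-j}\rho_jG\Big).
\]
By \eqref{number} and \eqref{Holder}, the integral of this over $v$ is $\les\rho_0\rho_{2\kl}\le\ep\rho_{2\kl}$.

\emph{Step 3: the commutator terms.} Insert \eqref{err}. For $i\le\kl-1$ we use $|U|_{j-i+1}\les\Theta^{j-i+1}G$. If $i=\kl$, then $j=\kl$, and we use $|U|_1\les\Theta_1G$. Thus
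\[
\int|y|^{r-1}|\mathrm{Err}_w|\,dv\les(\ep+e^{-\si\tau})\rho_{2\kl}+e^{-\si\tau}\Big(\sum_{i=1}^{\kl-1}\GG_i\,\rho_{2\kl-i+1}+\GG_\kl\,\rho_{2\kl}^{1/2}\xi^{1/2}\Big).
\]
By \eqref{Holder} and Lemma \ref{interp}, for $i\le\kl-1$,
\[
\int\GG_i\,\rho_{2\kl-i+1}\,dx\le\|\GG_i\|_{L^{2\kl/(i-1)}}\|\rho_0\|_{L^\infty}^{\frac{i-1}{2\kl}}\MM^{1-\frac{i-1}{2\kl}}\les\ep e^{\si\tau/2}\Kk .
\]
By Lemma \ref{moments},
\[
\int\GG_\kl\,\rho_{2\kl}^{1/2}\xi^{1/2}\,dx\le\Hh\,\MM^{1/2}\|\xi\|_{L^\infty}^{1/2}\les\ep e^{\si\tau/2}\Kk .
\]

\emph{Step 4: the moment term.} We have $\vh\cdot V\le q_M+C\ep$, and so $\TT\log\varpi\le-\si+C\ep$. Conservation of energy gives $\varpi(v)\le\varpi(v')+\varpi(u')$. By \eqref{structure},
\[
\LL(\varpi^{2\kl}G)\le-(2\kl\si-C\ep)\varpi^{2\kl}G+CQ^+(\Theta^{2\kl}G,G)+CQ^+(G,\Theta^{2\kl}G).
\]
The last two terms again have integral $\les\ep\rho_{2\kl}$ over $v$.

\emph{Step 5: summation.} Sum over all the terms of \eqref{Theta}, using \eqref{conserve} for the constant term. By \eqref{div}, and since $|\pr E|+|\WW|\les\ep$,
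\[
\frac{d\MM}{d\tau}\le\iint\LL(\Theta^{2\kl}G)\,dv\,dx+C\ep\MM\le-2\kl\si\Big(\MM-\int\rho_0\,dx\Big)+C\ep\MM+Ce^{-\si\tau/2}\Kk .
\]
Taking $\ep$ small proves the proposition.
\end{proof}

\subsection{End of the Proof of Theorem \ref{M2}}
It remains to bound the number density. As in \cite{AHS}, we use a conservation law for the lowest-order estimate; here it is the conservation of particle number. By \eqref{conserve}, \eqref{div} and Lemmas \ref{frame} and \ref{moments},
\begin{equation}\label{density}
|\pr_\tau\rho_0|\les|E|\int|\pr G|\,dv+|\WW|\rho_0\les|E|e^{\la\tau}\xi+e^{-\si\tau}\rho_0\les e^{-\si\tau}\Kk .
\end{equation}
Let
\[
I(\tau)=\ep_0+\int_0^\tau e^{-\si\tau'/2}\Kk(\tau')\,d\tau' .
\]
Then $\|\rho_0\|_{L^\infty}\les I$. Since $I$ is increasing, Proposition \ref{energy} gives $\MM\les I$ as well. So $\Kk\les I$, and Gr\"onwall's inequality yields $\Kk\les\ep_0$. \qed

\section{Estimates for the Geometry and the Other Fields}\label{secgeo}
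This section proves Theorem \ref{M3}. By Theorem \ref{M2}, we may replace $\Kk$ by $\ep_0$ in Lemma \ref{moments}.

\subsection{Top-Order Estimates}
We use \eqref{eqY} in place of \eqref{eqA}. The system for $\U$ then has the form
\[
\pr_\tau\U=\mathbf A^CE_C\U+\mathbf L\U+\mathbf Q(\U,\U)+\sn\RR .
\]
Here $\mathbf A^C$ and $\mathbf L$ are constant matrices, and $\mathbf Q$ is a constant symmetric bilinear map. Their norms are bounded in terms of $D$ alone. By \eqref{eqK}--\eqref{eqmag} and the antisymmetry of $\Gamma_{IJL}$ in $J,L$, the principal terms contribute
\[
2E_C\big(K_{IJ}\Gamma_{IJC}-K_{CJ}Y_J+\Phi\Psi_C+\EE_J\HH_{CJ}\big)
\]
to $\pr_\tau|\U|^2$. This computation uses only the algebraic symmetries of the components, so it applies equally to $\pr^\alpha\U$.

Apply $\pr^\alpha$ with $|\alpha|=\kl$. Integrating the principal terms by parts costs $\|\pr E\|_{L^\infty}\les\ep$. Moser's commutator inequality gives
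\[
\|[\pr^\alpha,E_C]\U\|_{L^2}\les\|\pr E\|_{L^\infty}\|\pr^\kl\U\|_{L^2}+\|\pr^\kl E\|_{L^2}\|\pr\U\|_{L^\infty}\les\ep\|\pr^\kl\U\|_{L^2}.
\]
Let $\overline\U(\tau)$ be the spatial mean of $\U$. By \eqref{boot} and Lemma \ref{frame}, $|\overline\U|$ is bounded in terms of $D$ alone, and $\|\U-\overline\U\|_{L^\infty}\les\ep$. Moser's product inequality gives
\[
\|\pr^\alpha\mathbf Q(\U,\U)-2\mathbf Q(\overline\U,\pr^\alpha\U)\|_{L^2}\les\ep\|\pr^\kl\U\|_{L^2}.
\]
By Lemmas \ref{frame} and \ref{moments}, it also gives
\begin{align*}
\|\pr^\alpha(\sn\RR)\|_{L^2}&\les\|\sn\|_{L^\infty}\|\pr^\kl\RR\|_{L^2}+\|\pr^\kl\sn\|_{L^2}\|\RR\|_{L^\infty}\\
&\les\ep_0e^{(\kl-1)\la\tau}+\ep_0\|\pr^\kl\U\|_{L^2}.
\end{align*}
Summing over $\alpha$, we obtain
\begin{equation}\label{top}
\frac d{d\tau}\|\pr^\kl\U\|_{L^2}\le(C_0+C\ep)\|\pr^\kl\U\|_{L^2}+C\ep_0e^{(\kl-1)\la\tau}.
\end{equation}
The constant $C_0$ comes only from $\mathbf L$ and $2\mathbf Q(\overline\U,\cdot)$, which act on each $\pr^\alpha\U$ separately. It therefore depends only on $D$. By \eqref{parameters}, $\Hh'\le-\Hh+C\ep_0$. Hence $\Hh\les\ep_0$.

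\subsection{Lower-Order Estimates}
Let $\overline\Ll(\tau)=\ep_0+\sup_{[0,\tau]}\Ll$. Lemmas \ref{frame}, \ref{interp} and \ref{moments} give
\begin{equation}\label{sources}
\|E*\pr\U\|_{W^{1,\infty}}+\|\sn\RR\|_{W^{1,\infty}}\les e^{-4\si\tau}\overline\Ll .
\end{equation}
It follows from \eqref{eqK} and \eqref{eqpsi} that
\begin{equation}\label{Kdot}
\|\pr_\tau(K,\Phi)\|_{W^{1,\infty}}\les e^{-2\si\tau}\overline\Ll .
\end{equation}

Let $\zeta$ be a component of $(S,A,\Psi,\EE,\HH)$. By Proposition \ref{reduced},
\[
\pr_\tau\zeta+\kappa\zeta=(\Kc,\WW)*\WW+E*\pr\U+\sn\RR ,
\]
where $\kappa$ is given by the following table.
\[
\begin{array}{c|cccc}
\zeta&S_{IJL}&A_I,\ \Psi_I&\EE_I&\HH_{IJ}\ (I\ne J)\\\hline
\kappa&1-q_I-q_J+q_L&1-q_I&q_I&1-q_I-q_J
\end{array}
\]
In every case $\kappa\ge10\si$. For the last two entries, recall that $q_m\ge10\si$ unless $F\equiv0$, and that $D\ge3$. By Duhamel's formula and \eqref{sources},
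\[
e^{\si\tau}\|\WW\|_{W^{1,\infty}}\les\ep_0+\int_0^\tau e^{-9\si(\tau-\tau')}\big(\ep+e^{-3\si\tau'}\big)\overline\Ll(\tau')\,d\tau' .
\]
Combine this with \eqref{Kdot} and the last estimate of Lemma \ref{frame}. We get
\[
\overline\Ll(\tau)\les\ep_0+\ep\,\overline\Ll(\tau)+\int_0^\tau e^{-2\si\tau'}\overline\Ll(\tau')\,d\tau' .
\]
Absorbing the second term and applying Gr\"onwall's inequality gives $\Ll\les\ep_0$. This completes the proof of Theorem \ref{M3}. \qed

\section{The Continuation Criterion}\label{seccont}
We prove Theorem \ref{M4}. In this section, constants may depend on $\tau_*<\infty$ and on $\ep_0$.

By \eqref{boot}, $\U$ is bounded in $H^\kl$. Since
\[
\pr_\tau\log n=-\tr K,\qquad\pr_\tau\log\det e=\tr K,
\]
the lapse and the frame do not degenerate. This bounds the first three quantities in \eqref{criterion}. By \eqref{structure}, $\TT\log G\ge-C$. Also $|\TT\log M|\les1$. Hence $G\gtrsim M$.

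Next we bound $G/M$ from above. By \eqref{dominate}, the function $G_1=G^{1/2\kl}$ satisfies
\[
|\pr G_1|+|ZG_1|\les\Theta G_1 .
\]
Fix $v_*$, and consider the ball $|v-v_*|<v_*^0/2$. On it, $v_*^0/2<v^0<3v_*^0/2$. After rescaling this ball to unit size, the coordinate derivatives are therefore bounded multiples of the boosts. Since $2\kl>2D$, Morrey's inequality on the product of $\Tt^D$ with the ball gives
\[
\sup_xG(\tau,x,v_*)\les(v_*^0)^{-D}\iint_{v_*^0/2<v^0<3v_*^0/2}\Theta^{2\kl}G\,dv\,dx .
\]
Summing over dyadic shells, we get $\|G\|_\sharp\les\MM\le\ep$. By \eqref{structure} and Lemma \ref{pointwise},
\[
\TT(G/M)\les(1+\|G\|_\sharp)\|G\|_M\les\|G\|_M .
\]
Gr\"onwall's inequality now bounds $\|G\|_M$, and hence $\|(f,f_\circ)\|_M$. Finally, for $|w|\le\kl$,
\[
\iint\frac{|\DD^wU|^2}M\,dv\,dx\les\|G\|_M\iint\Theta^{2\kl}G\,dv\,dx\les1 .
\]
This bounds the norm in $\mathcal X^{\kl-1}$. \qed

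\section{Physical Conclusions}\label{secphys}
In this section $(\g,\psi,F,f)$ is a solution given by Theorem \ref{main}. The geometric arguments follow those of \cite{FRS,AHS}.

\subsection{Limiting Functions and Kasner-like Behavior}
\begin{prop}\label{limits}
As $\tau\to\infty$, the pair $(K,\Phi)$ converges in $W^{1,\infty}$, at the rate $\ep_0e^{-2\si\tau}$, to a limit $(K^\infty,\Phi^\infty)$. The eigenvalues $q_I^\infty(x)$ of $K^\infty/\tr K^\infty$ can be ordered so that $|q_I^\infty-q_I|\les\ep_0$. They satisfy
\[
\sum_Iq_I^\infty=1,\qquad\sum_I(q_I^\infty)^2+\Big(\frac{\Phi^\infty}{\tr K^\infty}\Big)^2=1 .
\]
The rescaled particle density $n\int f\,dv$ converges uniformly, and $|n^2T|\les\ep_0e^{-5\si\tau}$. In case \textup{(B)}, $f$ converges to a positive limit along every particle trajectory.
\end{prop}

\begin{proof}
The convergence of $(K,\Phi)$ follows from \eqref{Kdot} and \eqref{final}. The bound on the eigenvalues is Weyl's inequality. Lemmas \ref{frame} and \ref{moments} give the bound on $n^2T$. Multiplying the Hamiltonian constraint by $n^2$ gives
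\[
(\tr K)^2-|K|^2-\Phi^2=E*\pr\WW+\WW*\WW+\mathcal S=O(\ep_0e^{-\si\tau}).
\]
The Kasner relations follow in the limit. The estimate \eqref{density} holds also for $\int h\,dv$ in place of $\rho_0$, so this quantity converges. In case (B), the proof of Proposition \ref{positive} shows that $\TT\log f$ is integrable in $\tau$.
\end{proof}

\subsection{Curvature Blow-up}
\begin{prop}
The mean curvature satisfies $\tr k\approx n^{-1}=e^{(1+O(\ep_0))\tau}$, and
\[
\frac{\mathbf R^{\alpha\beta\mu\nu}\mathbf R_{\alpha\beta\mu\nu}}{(\tr k)^4}=4\sum_I(q_I^\infty)^2(1-q_I^\infty)^2+4\sum_{I<J}(q_I^\infty q_J^\infty)^2+O(\ep_0e^{-\si\tau}).
\]
In particular, the Kretschmann scalar tends to infinity uniformly as $\tau\to\infty$. Every causal geodesic is incomplete in that direction.
\end{prop}

\begin{proof}
The first claim follows from \eqref{eqE} and $\tr K=1+O(\ep_0)$. By the Gauss and Codazzi equations, \eqref{Einstein} and \eqref{final}, we have, up to errors $O(\ep_0e^{-\si\tau})$,
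\begin{gather*}
n^2\mathbf R_{IJLC}=K_{IL}K_{JC}-K_{IC}K_{JL},\qquad n^2\mathbf R_{0IJL}=0,\\
n^2\mathbf R_{0I0J}=(\tr K)K_{IJ}-K_{IC}K_{CJ}.
\end{gather*}
Replacing $K$ by $K^\infty$ and diagonalizing gives the formula. Its leading term is bounded below by a positive constant, because $0<q_M<1$.

Along a causal geodesic with tangent $(v^0,v)$, the affine length is $\int n\,d\tau/v^0$. For a unit timelike geodesic, $v^0\ge1$. For a null geodesic,
\[
\frac d{d\tau}\log v^0=\vh\cdot V\ge q_m-C\ep_0 ,
\]
and $q_m>-1$ by \eqref{strong}. In both cases the integral is finite.
\end{proof}

\end{document}
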